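\documentclass[12pt]{article}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\SL}{\mathrm{SL}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Comparison theorems for word length \\ in lattices of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On a negatively curved surface, the word lengths of geodesics of length at most $T$ have Gaussian fluctuations of size $\sqrt T$. We show that in higher rank these fluctuations can disappear. For $n\ge 3$ and every finite generating set of $\SL_n(\Z)$, the word length of a random matrix of norm at most $X$ has mean asymptotic to $A\log X$ and bounded variance. More generally, in any irreducible lattice of higher rank, the word length of a typical element is asymptotic to an invariant Finsler distance, and its fluctuations are bounded in terms of the distance to the walls of the Weyl chamber. We also show that in certain cocompact lattices the largest word length is asymptotic to the typical one, and that the optimal Euclidean algorithm for three or more integers has bounded variance.
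\end{abstract}

\section{Introduction}

\subsection{Background}

An element $\gamma$ of the fundamental group of a Riemannian manifold has a geometric length $l(\gamma)$ and, once a finite symmetric generating set is chosen, a word length $|\gamma|$. For closed geodesics on a compact negatively curved surface the relation between them is well understood. Pollicott and Sharp \cite{PS} showed that the average of $|\gamma|/l(\gamma)$ over $l(\gamma)<T$ converges. Cantrell and Pollicott \cite{CP} showed that, for the standard generators, the word length on this set has
\begin{equation}\label{surface}
\text{mean } AT+O(1)\quad\text{and}\quad \text{variance } \sigma^2T+O(1),\qquad \sigma^2>0,
\end{equation}
and satisfies a central limit theorem. Gekhtman, Taylor and Tiozzo \cite{GTT} proved a central limit theorem with the roles of the two lengths exchanged. The arithmetic counterpart is the Gaussian law for the number of divisions in Euclid's algorithm, due to Hensley \cite{He} and to Baladi and Vall\'ee \cite{BV}.

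We study the same comparison for locally symmetric spaces of higher rank. The basic example is $\Gamma=\SL_n(\Z)$ with $n\ge3$. Fix a norm on $n\times n$ matrices and put
$$
B_X=\{\gamma\in\Gamma:\|\gamma\|\le X\}.
$$
Duke, Rudnick and Sarnak \cite{DRS} proved that $\#B_X\sim cX^{n^2-n}$. Lubotzky, Mozes and Raghunathan \cite{LMR} proved that
\begin{equation}\label{lmr}
C^{-1}\log\|\gamma\|-C\le|\gamma|\le C\log\|\gamma\|+C .
\end{equation}
We know of no earlier result on the distribution of $|\gamma|$ between these bounds.

\subsection{New comparison results}

Our main result says that the mean behaves as in \eqref{surface}, to leading order, but that the variance does not grow at all.

\begin{thm}[Bounded variance]\label{main}
Let $n\ge3$, let $\Gamma$ be $\SL_n(\Z)$ or any other lattice in $\SL_n(\R)$, and fix any finite symmetric generating set. Let $m_X$ be the average of $|\gamma|$ over $B_X$. There are constants $A,C,c>0$ such that $m_X\sim A\log X$ as $X\to\infty$, and
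$$
\frac{1}{\#B_X}\,\#\bigl\{\gamma\in B_X:\ \bigl||\gamma|-m_X\bigr|>r\bigr\}\le Ce^{-cr}
$$
for all $r\ge0$ and all large $X$. In particular,
$$
\frac1{\#B_X}\sum_{\gamma\in B_X}\bigl(|\gamma|-m_X\bigr)^2=O(1).
$$
\end{thm}

Thus an interval of fixed length contains the word lengths of $99\%$ of the matrices in $B_X$, however large $X$ is. Since word lengths are integers, no normalisation of them has a non-degenerate Gaussian limit.

For some lattices the typical behaviour is also the worst possible, so that $A$ is the optimal constant in the upper bound in \eqref{lmr}. Recall that the elements of reduced norm one in an order of a central division algebra over $\mathbb Q$, of odd degree $n\ge 3$, form a cocompact lattice in $\SL_n(\R)$.

\begin{thm}[Longest words]\label{max}
Let $\Gamma$ be such a lattice, with $n\ge3$ prime. With $A$ as in Theorem \ref{main},
$$
\max_{\gamma\in B_X}|\gamma|\sim A\log X\quad\text{as }X\to\infty .
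$$
Moreover, every conjugacy class of spectral radius at most $X$ contains an element of word length at most $(A+o(1))\log X$.
\end{thm}

There is a parallel result for the Euclidean algorithm. For a primitive vector $v\in\Z^n$, let $s(v)$ be the least number of operations $v_i\mapsto v_i\pm v_j$ $(i\ne j)$ that transform $v$ into $(1,0,\dots,0)$.

\begin{thm}[Optimal Euclidean algorithm]\label{euclid}
Let $n\ge3$. There are $C,c>0$ and numbers $s_X\asymp\log X$ such that, for all large integers $X$ and all $r\geq 0$, the proportion of primitive vectors $v\in\{1,\dots,X\}^n$ with $|s(v)-s_X|>r$ is at most $Ce^{-cr}$.
\end{thm}

\subsection{Limit theorems for general lattices}

Theorem \ref{main} is a case of a general statement. Throughout, $G$ is a connected semisimple linear Lie group without compact factors and of real rank at least two, and $\Gamma<G$ is an irreducible lattice, not necessarily cocompact. Fix a Cartan decomposition $G=Ke^{\fa^+}K$, where $\fa^+\subset\fa$ is a closed Weyl chamber. Let $\kappa:G\to\fa^+$ be the Cartan projection and let $2\rho$ be the sum of the positive roots, counted with multiplicity. The length of the geodesic loop representing $\gamma$ is $l(\gamma)=\|\kappa(\gamma)\|$. For $a\in\fa^+$ consider the shell
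$$
\Gamma(a)=\{\gamma\in\Gamma:\|\kappa(\gamma)-a\|\le r_0\}.
$$
Here $r_0$ is a constant depending on $\Gamma$, fixed in Section 4, for which $\#\Gamma(a)\asymp e^{2\rho(a)}$.

A \emph{length function} is a map $|\cdot|:\Gamma\to[0,\infty)$ with $|\gamma\gamma'|\le|\gamma|+|\gamma'|$. Examples are word lengths, and the displacement of a point under any isometric action of $\Gamma$. In Theorems \ref{shape}, \ref{walls} and \ref{balls} the length function is arbitrary.

\begin{thm}[Asymptotic average]\label{shape}
There is a convex, positively homogeneous function $N:\fa\to[0,\infty)$, invariant under the Weyl group, such that
$$
\frac1{\#\Gamma(a)}\sum_{\gamma\in\Gamma(a)}\bigl||\gamma|-N(a)\bigr|=o(\|a\|)\quad\text{as }a\to\infty\text{ in }\fa^+ .
$$
For a word length, $N$ is a norm.
\end{thm}

So, on typical elements, a word metric is asymptotic to the $G$-invariant Finsler metric $N\circ\kappa$. This gives an analogue of the theorem of Pollicott and Sharp.

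\begin{cor}\label{riem}
For a word length, the average of $|\gamma|/l(\gamma)$ over $\{\gamma\in\Gamma:0<l(\gamma)<T\}$ has a positive limit as $T\to\infty$.
\end{cor}

Let $\delta(a)$ be the distance from $a$ to the union of the walls $\ker\alpha$, where $\alpha$ runs over the roots.

\begin{thm}[Fluctuations]\label{walls}
There are a Lipschitz function $m:\fa\to\R$ with $0\le m(a)-N(a)=o(\|a\|)$, and constants $C,c>0$, such that for all $a\in\fa^+$ and $r\ge0$
$$
\frac1{\#\Gamma(a)}\,\#\bigl\{\gamma\in\Gamma(a):\ \bigl||\gamma|-m(a)\bigr|>C\delta(a)+r\bigr\}\le Ce^{-cr}.
$$
\end{thm}

When elements are counted by the size of their entries, they usually do stay near a wall. Let $\tau$ be a finite-dimensional irreducible real representation of $G$ with finite kernel and highest restricted weight $\lambda$. Put $B_X^\tau=\{\gamma\in\Gamma:\|\tau(\gamma)\|\le X\}$.

\begin{thm}[Norm balls]\label{balls}
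If $\lambda$ is not proportional to $\rho$, then there are $C,c>0$ such that for all large $X$
$$
\frac1{\#B^\tau_X}\sum_{\gamma\in B^\tau_X}\exp\Bigl(c\,\bigl||\gamma|-m(\kappa(\gamma))\bigr|\Bigr)\le C .
$$
If moreover $\rho$ attains its maximum on $\{a\in\fa^+:\lambda(a)=1\}$ at a single point $w$, then the same holds with $m(\kappa(\gamma))$ replaced by $m(w\log X)$.
\end{thm}

For general length functions, proximity to a wall is exactly what makes the fluctuations bounded.

\begin{prop}\label{sharp}
Let $a_j\in\fa^+$ with $\delta(a_j)\to\infty$. After passing to a subsequence, there are a length function with $|\gamma|/l(\gamma)\to1$ as $l(\gamma)\to\infty$, a constant $c>0$, and subsets $E_j,E_j'\subset\Gamma(a_j)$, each with at least $c\,\#\Gamma(a_j)$ elements, such that
$$
\min_{\gamma\in E_j}|\gamma|-\max_{\gamma\in E'_j}|\gamma|\to\infty .
$$
\end{prop}

Three questions are left open. We obtain no rate in $m(a)-N(a)=o(\|a\|)$. We do not determine the size of the fluctuations of a word length far from the walls, which is where most elements of a Riemannian ball lie. And our statistical results count group elements, rather than conjugacy classes as in \cite{CP}.

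Some earlier work is close in spirit. Abels and Margulis \cite{AM} compared coarsely geodesic invariant metrics on $G$ itself with Finsler metrics. Theorem \ref{shape} is a shape theorem of the kind familiar from first passage percolation, see \cite{Bo}. The nearest precedent that we know for Theorem \ref{walls} is due to Benjamini and Maillard \cite{BM}, who bounded logarithmically the fluctuations of first passage percolation on the product of a tree and a line.

The proofs use no symbolic coding. We extend the length function to a $\Gamma$-invariant Lipschitz function $D$ on $G\times G$, and regard $D(g,ge^a)$ as a random variable on $\Gamma\backslash G$. When $a$ lies on a wall, $e^a$ commutes with a non-amenable subgroup. A bounded element of that subgroup moves \emph{both} $g$ and $ge^a$ by a bounded amount, however large $a$ is, and the spectral gap of the subgroup then forces concentration. Comparing parallel orbits is the idea behind the cocycle rigidity of Katok and Spatzier \cite{KaSp}. The passage from a spectral gap to concentration goes back to Gromov and Milman \cite{GM}. The averaging over a commuting unipotent group in Section 5 is close to a step in the work of Brown, Fisher and Hurtado \cite{BFH}.

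Sections 2--4 prove Theorems \ref{main}, \ref{shape}, \ref{walls} and \ref{balls}. Sections 5, 6 and 7 prove Theorem \ref{max}, Proposition \ref{sharp} and Theorem \ref{euclid}, respectively. The constants $C,c>0$ may change from line to line, but never depend on $a$, $r$ or $X$.

\section{A continuous model for word length}

\subsection{Lattices and symmetric spaces}

Let $d(g,h)$ be the Riemannian distance between $gK$ and $hK$ in $G/K$. Thus $d(g,h)=\|\kappa(g^{-1}h)\|$, and $d(ge^a,ge^b)=\|a-b\|$ for $a,b\in\fa$. We shall use the standard inequality
\begin{equation}\label{cartan}
\|\kappa(g_1gg_2)-\kappa(g)\|\le d(1,g_1)+d(1,g_2).
\end{equation}
Let $Y=\Gamma\backslash G$, with its right invariant probability measure $\mu$, and let $\vol$ be the corresponding Haar measure on $G$. In the coordinates $g=ke^ak'$ it is a constant multiple of $J(a)\,dk\,da\,dk'$, where $J(a)=\prod_{\alpha>0}\sinh\alpha(a)$, the roots being counted with multiplicity. Consequently, for each fixed $R>0$,
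\begin{equation}\label{haar}
\vol\{g:\|\kappa(g)-a\|\le R\}\asymp e^{2\rho(a)}\qquad(a\in\fa^+).
\end{equation}
For the lower bound, integrate over $a+O$, where $O$ is a fixed small ball near the origin with closure in the interior of $\fa^+$.

We need two known results.

\begin{lemma}[Lubotzky--Mozes--Raghunathan \cite{LMR}]\label{LMR}
The group $\Gamma$ is finitely generated, and every word length on $\Gamma$ is bounded above by a constant multiple of $l(\gamma)+1$.
\end{lemma}

\begin{lemma}[Strong spectral gap]\label{gap}
Let $\pi$ be the representation of $G$ on the space $L^2_0(Y)$ of square integrable functions of mean zero. There is $p<\infty$ such that the matrix coefficients of $\pi$ belong to $L^p(G)$ for a dense subspace of vectors.
\end{lemma}

For simple $G$, and so for Theorem \ref{main}, Lemma \ref{gap} is due to Cowling \cite{Co}. For general irreducible lattices see \cite{KeSa} and the references there. We also recall the Howe--Moore theorem, by which $e^a$ acts mixingly on $Y$ for every $a\in\fa\setminus\{0\}$.

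\subsection{Extending the length function}

Fix a length function. By subadditivity and Lemma \ref{LMR}, there is $\Lambda>0$ with
\begin{equation}\label{Lambda}
|\gamma^{-1}\gamma'|\le\Lambda\,d(\gamma,\gamma')+\Lambda\qquad(\gamma,\gamma'\in\Gamma).
\end{equation}
Following McShane's formula for Lipschitz extensions, define
$$
D(g,h)=\Lambda+\inf_{\gamma,\gamma'\in\Gamma}\Bigl(\Lambda\,d(g,\gamma)+|\gamma^{-1}\gamma'|+\Lambda\,d(\gamma',h)\Bigr),\qquad g,h\in G.
$$

\begin{lemma}\label{D}
The function $D$ has the following properties.
\begin{enumerate}
\item It is $\Lambda$-Lipschitz for $d$ in each variable, and $D(\gamma gk,\gamma hk')=D(g,h)$ for $\gamma\in\Gamma$ and $k,k'\in K$.
\item $D(g,g')\le D(g,h)+D(h,g')$.
\item $\bigl|D(1,\gamma)-|\gamma|\bigr|\le\Lambda$ for $\gamma\in\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part 1 is immediate. For $\gamma_1,\dots,\gamma_4\in\Gamma$, \eqref{Lambda} gives
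$$
|\gamma_1^{-1}\gamma_4|\le|\gamma_1^{-1}\gamma_2|+\Lambda\,d(\gamma_2,h)+\Lambda+\Lambda\,d(h,\gamma_3)+|\gamma_3^{-1}\gamma_4| .
$$
Adding $\Lambda+\Lambda d(g,\gamma_1)+\Lambda d(\gamma_4,g')$ and taking infima proves part 2. Finally, $D(1,\gamma)\le\Lambda+|\gamma|$ by definition, and the inequality
$$
|\gamma|\le\Lambda\,d(1,\gamma_1)+|\gamma_1^{-1}\gamma_2|+\Lambda\,d(\gamma_2,\gamma)+2\Lambda
$$
gives $|\gamma|\le D(1,\gamma)+\Lambda$.
\end{proof}

For $a\in\fa$ define a continuous function $F_a:Y\to(0,\infty)$ by
$$
F_a(\Gamma g)=D(g,ge^a).
$$
Lemma \ref{D} gives
\begin{equation}\label{sub}
F_{a+b}(y)\le F_a(y)+F_b(ye^a),\qquad |F_a-F_b|\le\Lambda\|a-b\| .
\end{equation}
If $k\in K$ normalises $\fa$, then
\begin{equation}\label{weyl}
F_{\mathrm{Ad}(k)a}(y)=F_a(yk).
\end{equation}
The key property is the following. If $u\in G$ commutes with $e^a$, then $F_a(\Gamma gu)=D(gu,ge^au)$, and hence
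\begin{equation}\label{commute}
|F_a(yu)-F_a(y)|\le2\Lambda\,d(1,u).
\end{equation}
The right hand side does not depend on $a$.

\begin{prop}\label{model}
The functions $F_a$ are integrable, and $m(a)=\int F_a\,d\mu$ is Lipschitz. Moreover:
\begin{enumerate}
\item $\mu\{|F_a-m(a)|>2\Lambda\delta(a)+r\}\le Ce^{-cr}$ for all $a\in\fa$ and $r\ge0$.
\item The limit $N(a)=\lim_{t\to\infty}m(ta)/t$ exists. It is convex, positively homogeneous and Weyl invariant, it satisfies $0\le N\le m$, and
$$\int|F_a-N(a)|\,d\mu=o(\|a\|)\quad\text{as }\|a\|\to\infty.$$
For a word length, $N$ is a norm.
\end{enumerate}
\end{prop}

\section{Proof of Proposition \ref{model}}

\subsection{Expansion and concentration}

Let a group act on the right on a probability space, preserving the measure. Call a finite subset $\Sigma$ of the group \emph{$\epsilon$-expanding} if
$$
\max_{u\in\Sigma}\|f(\cdot\,u)-f\|_2\ge\epsilon\|f\|_2
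$$
for every $f\in L^2$ of mean zero.

\begin{lemma}\label{conc}
Suppose that $\Sigma$ is $\epsilon$-expanding. Let $F$ be a real measurable function with median $M$, such that $|F(yu)-F(y)|\le b$ for all $y$ and all $u\in\Sigma$. Then
$$
\mu\{|F-M|>jb\}\le(1+\epsilon^2/4)^{-j}\qquad(j=0,1,2,\dots).
$$
\end{lemma}

\begin{proof}
Let $\mu(E)\le1/2$ and take $f=1_E-\mu(E)$. For some $u\in\Sigma$ we have $\mu(Eu\,\triangle\,E)\ge\epsilon^2\mu(E)/2$, and so $\mu(E\cup Eu)\ge(1+\epsilon^2/4)\mu(E)$. The sets $E_j=\{F>M+jb\}$ have measure at most $1/2$, and $E_{j+1}\cup E_{j+1}u\subset E_j$. Hence $\mu(E_j)\le\frac12(1+\epsilon^2/4)^{-j}$. The same argument applies to $-F$.
\end{proof}

\begin{lemma}\label{free}
For every root $\alpha$ there are $\epsilon>0$ and a finite set $\Sigma_\alpha\subset G$ which is $\epsilon$-expanding on $Y$ and commutes with $e^a$ for all $a\in\ker\alpha$.
\end{lemma}

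\begin{proof}
A non-zero vector in the root space $\mathfrak g_\alpha$ and its image under the Cartan involution generate a copy of $\mathfrak{sl}_2(\R)$ which commutes with $\ker\alpha$. The corresponding closed subgroup of $G$ contains a discrete free group $H$ on two generators. Let $\Sigma_\alpha$ consist of these generators.

Choose an integer $q\ge p/2$. By Lemma \ref{gap}, $\pi^{\otimes q}$ has square integrable matrix coefficients on a dense subspace. It is therefore contained in a multiple of the regular representation of $G$ (see \cite{CHH}). Since $H$ is discrete, the restriction of $\pi^{\otimes q}$ to $H$ is contained in a multiple of $\ell^2(H)$.

If $\Sigma_\alpha$ were not $\epsilon$-expanding for any $\epsilon>0$, then $\pi$ would have almost $H$-invariant unit vectors. Their $q$th tensor powers would be almost $H$-invariant unit vectors in a multiple of $\ell^2(H)$. This is impossible because $H$ is not amenable.
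\end{proof}

\subsection{For $a$ close to a wall}

Let $a\in\ker\alpha$. By \eqref{commute} and Lemma \ref{free}, Lemma \ref{conc} applies to $F_a$. There are finitely many roots, so $\epsilon$ and $b$ can be taken independent of $a$ and $\alpha$. It follows that $F_a$ is integrable, that its mean is within $C$ of its median, and that
\begin{equation}\label{onwall}
\mu\{|F_a-m(a)|>r\}\le Ce^{-cr}.
\end{equation}

For general $a$, choose $a'$ on a wall with $\|a-a'\|=\delta(a)$. By \eqref{sub}, $F_a$ is integrable, $m$ is $\Lambda$-Lipschitz, and
$$
|F_a-m(a)|\le|F_{a'}-m(a')|+2\Lambda\delta(a).
$$
Together with \eqref{onwall}, this proves part 1.

\subsection{For general $a$}

By \eqref{sub} and \eqref{weyl}, the function $m$ is non-negative, subadditive, Lipschitz and Weyl invariant. Hence the limit $N(a)$ exists and equals $\inf_{t>0}m(ta)/t$. It inherits these four properties and is positively homogeneous, so it is convex.

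Let $a\ne0$. Since $e^a$ is ergodic, Kingman's subadditive ergodic theorem \cite{Ki} shows that $F_{ta}/t\to N(a)$ in $L^1(\mu)$ as $t\to\infty$ through the integers. By \eqref{sub} the same holds for real $t$. The maps $a\mapsto F_{ta}/t$ are all $\Lambda$-Lipschitz into $L^1(\mu)$, so the convergence is uniform on the unit sphere of $\fa$. This is the required estimate.

For a word length, $D$ is symmetric, so $F_{-a}(ye^a)=F_a(y)$ and $N(-a)=N(a)$. Also $|\gamma|\ge c\,l(\gamma)$ for some $0<c\le\Lambda$, because there are finitely many generators. Thus $D\ge c\,d$, and so $N(a)\ge c\|a\|$. Hence $N$ is a norm. \qed

\section{Asymptotic results}

\subsection{From measure to counting}

For $\gamma\in\Gamma$, $a\in\fa^+$ and $R>0$ put
$$
U_R(\gamma,a)=\{g\in G:\ d(g,1)\le R,\ d(ge^a,\gamma)\le R\}.
$$
By Lemma \ref{D},
\begin{equation}\label{compare}
\bigl|F_a(\Gamma g)-|\gamma|\bigr|\le(2R+1)\Lambda\qquad\text{for }g\in U_R(\gamma,a).
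\end{equation}

Let $\omega_1,\dots,\omega_k\in\fa^+$ be the basis dual to the simple roots. Choose $R_0\ge\sum_i\|\omega_i\|$ so large that $Y_0=\{\Gamma g:d(g,1)\le R_0\}$ has measure at least $0.95$. Set $r_0=2R_0$ and $R_1=r_0+3$.

\begin{lemma}\label{volume}
For $\gamma\in\Gamma(a)$,
$$
\vol U_{R_0}(\gamma,a)\le Ce^{-2\rho(a)}\quad\text{and}\quad\vol U_{R_1}(\gamma,a)\ge ce^{-2\rho(a)} .
$$
\end{lemma}

\begin{proof}
For $h\in G$ let
$$
\phi_R(h)=\vol\{g:\ d(g,1)\le R,\ d(gh,\gamma)\le R\}.
$$
This function is bi-invariant under $K$. By Fubini's theorem its integral is $\vol\{g:d(g,1)\le R\}^2$, which does not depend on $\gamma$. Also $\phi_R(e^{a})\le\phi_{R+\|a-a'\|}(e^{a'})$.

Thus $\phi_{R_0+1}(h)\ge\phi_{R_0}(e^a)$ whenever $\|\kappa(h)-a\|\le1$. Integrating over such $h$ and using \eqref{haar} gives the first bound.

By \eqref{cartan}, $\phi_1$ is supported where $\|\kappa(h)-a\|\le r_0+2$, and on that set $\phi_1(h)\le\phi_{R_1}(e^a)$. Integrating gives the second bound.
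\end{proof}

\begin{lemma}\label{transfer}
Let $a\in\fa^+$ and $E\subset\Gamma(a)$, and let $Z\subset Y$ be measurable.
\begin{enumerate}
\item If $\Gamma g\in Z$ for all $\gamma\in E$ and $g\in U_{R_1}(\gamma,a)$, then $\#E\le Ce^{2\rho(a)}\mu(Z)$.
\item If $E$ contains every $\gamma\in\Gamma(a)$ for which $\Gamma g\in Z$ for some $g\in U_{R_0}(\gamma,a)$, then $\#E\ge ce^{2\rho(a)}(\mu(Z)-0.1)$.
\end{enumerate}
In particular, $\#\Gamma(a)\asymp e^{2\rho(a)}$.
\end{lemma}

\begin{proof}
Let $P=\#\{\gamma\in\Gamma:l(\gamma)\le2R_1\}$. A point of $Y$ has at most $P$ lifts $g$ with $d(g,1)\le R_1$. For each of them there are at most $P$ elements $\gamma$ with $d(ge^a,\gamma)\le R_1$. So, in part 1,
$$
\sum_{\gamma\in E}\vol U_{R_1}(\gamma,a)\le P^2\mu(Z),
$$
and Lemma \ref{volume} applies.

For part 2, the set of $y\in Z\cap Y_0$ with $ye^a\in Y_0$ has measure at least $\mu(Z)-0.1$. Each such $y$ has a lift in $U_{R_0}(\gamma,a)$ for some $\gamma\in\Gamma$. By \eqref{cartan} this $\gamma$ belongs to $\Gamma(a)$, and hence to $E$. Again Lemma \ref{volume} applies.

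For the last assertion take $E=\Gamma(a)$ and $Z=Y$.
\end{proof}

\subsection{Proofs of Theorems \ref{shape} and \ref{walls} and Corollary \ref{riem}}

By \eqref{compare} and Lemma \ref{transfer}, for all real $x$ and $r\ge 0$,
\begin{equation}\label{tails}
\frac{\#\{\gamma\in\Gamma(a):\bigl||\gamma|-x\bigr|>r+(2R_1+1)\Lambda\}}{\#\Gamma(a)}\le C\mu\{|F_a-x|>r\}.
\end{equation}
Take $x=N(a)$ and integrate over $r$. Part 2 of Proposition \ref{model} then gives Theorem \ref{shape}, and it also shows that $0\le m(a)-N(a)=o(\|a\|)$. Taking $x=m(a)$ and using part 1 gives Theorem \ref{walls}.

For Corollary \ref{riem}, let $a_0\in\fa^+$ be the unit vector at which $\rho$ is largest. Since $\#\Gamma(a)\asymp e^{2\rho(a)}$, for each $\eta>0$ the proportion of elements with $l(\gamma)<T$ and $\|\kappa(\gamma)-Ta_0\|>\eta T$ tends to zero. The ratios $|\gamma|/l(\gamma)$ are bounded, by Lemma \ref{LMR} and discreteness. Theorem \ref{shape} now shows that their average tends to $N(a_0)>0$. \qed

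\subsection{Proofs of Theorems \ref{balls} and \ref{main}}

Put $T=\log X$. We have $\log\|\tau(g)\|=\lambda(\kappa(g))+O(1)$. Since $\tau$ has finite kernel it is proper, so $\lambda(\omega_i)>0$ for all $i$. Define
$$
h=\max_i\frac{2\rho(\omega_i)}{\lambda(\omega_i)}>0,\qquad\epsilon_i=h\lambda(\omega_i)-2\rho(\omega_i)\ge0,\qquad I=\{i:\epsilon_i=0\}.
$$
The hypothesis that $\lambda$ is not proportional to $\rho$ says that $I\ne\{1,\dots,k\}$.

Let $\mathcal A$ be the set of points $a=\sum t_i\omega_i$ with integers $t_i\ge0$. The shells $\Gamma(a)$, $a\in\mathcal A$, cover $\Gamma$ with bounded multiplicity. For a suitable constant $C_1$, those with $\lambda(a)\le T+C_1$ cover $B^\tau_X$, and those with $\lambda(a)\le T-C_1$ are contained in it. We have
\begin{equation}\label{rho}
2\rho(a)=hT-h\,(T-\lambda(a))-\sum_{i\notin I}\epsilon_it_i .
\end{equation}
Summing over those $a$ with $t_i=0$ for $i\notin I$, we find that $\#B^\tau_X\ge ce^{hT}T^{\#I-1}$ for large $X$.

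Now put
$$
\Delta(a)=|T-\lambda(a)|+\sum_{i\notin I}t_i .
$$
If the $t_i$ for $i\notin I$ are fixed, and so is the integer part of $T-\lambda(a)\ge-C_1$, there remain $O(T^{\#I-1})$ choices of $a\in\mathcal A$. So \eqref{rho} shows that, for some $c_0>0$,
\begin{equation}\label{near}
\sum_{a\in\mathcal A,\ \lambda(a)\le T+C_1}e^{2\rho(a)+c_0\Delta(a)}\le Ce^{hT}T^{\#I-1}\le C\,\#B^\tau_X .
\end{equation}

Since some index lies outside $I$, we have $\delta(a)\le C\Delta(a)$. Theorem \ref{walls} therefore gives, for all sufficiently small $c>0$,
\begin{equation}\label{moment}
\sum_{\gamma\in\Gamma(a)}e^{c\,||\gamma|-m(a)|}\le Ce^{2\rho(a)+c_0\Delta(a)/2}.
\end{equation}
On $\Gamma(a)$ we have $m(\kappa(\gamma))=m(a)+O(1)$. Summing \eqref{moment} over $a$ and using \eqref{near} proves the first assertion of Theorem \ref{balls}.

Under the extra hypothesis, $I$ consists of one index $i$ and $w=\omega_i/\lambda(\omega_i)$. Then $\|a-Tw\|\le C\Delta(a)$, and so $|m(a)-m(Tw)|\le C\Delta(a)$. For small $c$, replacing $m(a)$ by $m(Tw)$ in \eqref{moment} costs a factor of at most $e^{c_0\Delta(a)/2}$. This is still covered by \eqref{near}, which proves the second assertion.

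Finally, let $G=\SL_n(\R)$, with its standard representation. Then $\lambda(a)=a_1$ is the first diagonal entry, and
$$
\lambda(\omega_i)=\frac{n-i}n,\qquad2\rho(\omega_i)=i(n-i),\qquad 1\le i\le n-1.
$$
The ratio $2\rho(\omega_i)/\lambda(\omega_i)=ni$ is largest only at $i=n-1$. For $n\ge3$ both hypotheses of Theorem \ref{balls} hold, with
$$
w=\operatorname{diag}(1,\dots,1,1-n).
$$
It follows that $m_X=m(w\log X)+O(1)\sim A\log X$, where $A=N(w)>0$. The tail bound in Theorem \ref{main} follows from Markov's inequality. \qed

\section{The longest words}

Let $\Gamma$ be as in Theorem \ref{max}, and keep $w$ and $A=N(w)$ as above. The unipotent group $u_s=I+sE_{12}$ commutes with $e^{tw}$, because $n\ge3$.

\begin{lemma}\label{ue}
The flow $u_s$ on $Y$ is uniquely ergodic.
\end{lemma}

\begin{proof}
By Ratner's theorem \cite{Ra}, an ergodic invariant probability measure is the $H$-invariant measure on a closed orbit $\Gamma gH$, where $H$ is a closed connected subgroup containing $u_s$. Then $\Gamma\cap gHg^{-1}$ is a lattice in $gHg^{-1}$. By the Borel density theorem its Zariski closure contains the unipotent group $gu_sg^{-1}$.

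This Zariski closure is a $\mathbb Q$-subgroup of the norm one group of a division algebra of prime degree. In such a group every proper connected $\mathbb Q$-subgroup is a torus \cite{GG}. Hence $\Gamma\cap gHg^{-1}$ is Zariski dense. The Lie algebra of $H$ is therefore a non-zero ideal of $\mathfrak{sl}_n(\R)$, and $H=G$.
\end{proof}

\begin{lemma}\label{uniform}
For every $\eta>0$ there is $C_\eta$ such that $F_{tw}(y)\le(A+2\eta)t+C_\eta$ for all $y\in Y$ and $t\ge0$.
\end{lemma}

\begin{proof}
Choose $t_0>0$ with $m(t_0w)\le(A+\eta)t_0$. The space $Y$ is compact and $F_{t_0w}$ is continuous. By Lemma \ref{ue} there is $R>0$ with
$$
\frac1R\int_0^RF_{t_0w}(yu_s)\,ds\le(A+2\eta)t_0\qquad\text{for all }y\in Y.
$$
Let $b=2\Lambda\max_{0\le s\le R}d(1,u_s)$. For an integer $q\ge1$, \eqref{commute} and \eqref{sub} give
\begin{align*}
F_{qt_0w}(y)&\le b+\frac1R\int_0^RF_{qt_0w}(yu_s)\,ds\\
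&\le b+\sum_{j=0}^{q-1}\frac1R\int_0^RF_{t_0w}(ye^{jt_0w}u_s)\,ds\le b+(A+2\eta)qt_0 .
\end{align*}
The Lipschitz bound in \eqref{sub} deals with the remaining values of $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{max}]
Let $w_j=I-nE_{jj}$, $1\le j\le n$, be the Weyl conjugates of $w$. By \eqref{weyl}, Lemma \ref{uniform} holds for each of them. Write $\gamma=ke^ak'$ with $a=\operatorname{diag}(a_1,\dots,a_n)\in\fa^+$, and put $t_j=(a_1-a_j)/n\ge0$. Then
$$
a=\sum_jt_jw_j,\qquad\sum_jt_j=a_1=\log\|\gamma\|+O(1).
$$
By Lemma \ref{D}, \eqref{sub} and Lemma \ref{uniform},
$$
|\gamma|\le\Lambda+F_a(\Gamma k)\le\Lambda+(A+2\eta)a_1+nC_\eta .
$$
Hence $\max_{B_X}|\gamma|\le(A+o(1))\log X$. The reverse inequality holds because $m_X\sim A\log X$.

Every $\gamma\in\Gamma$ is semisimple, so $g^{-1}\gamma g$ is a normal matrix for some $g\in G$. After replacing $\gamma$ by a conjugate in $\Gamma$, we may take $g$ in a fixed compact set. Then $\|\gamma\|$ is at most a constant times the spectral radius of $\gamma$. This gives the statement about conjugacy classes.
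\end{proof}

\section{Directions far from the walls}

In this section we prove Proposition \ref{sharp}. Define a pseudometric on $\Gamma$ by
$$
\dist(\gamma,\gamma')=\min\{l(\sigma)+l(\sigma'):\ \sigma,\sigma'\in\Gamma,\ \gamma'=\sigma\gamma\sigma'\}.
$$

\begin{lemma}\label{split}
There is $c>0$ with the following property. For every $R>0$, if $\delta(a)$ is sufficiently large then there are subsets $E,E'\subset\Gamma(a)$, each with at least $c\,\#\Gamma(a)$ elements, such that $\dist(E,E')>R$.
\end{lemma}

\begin{proof}
Let $Q=\{g:d(1,g)\le R+2R_0\}$ and
$$
Q_a=e^{-a/2}Qe^{a/2}\cap e^{a/2}Qe^{-a/2}.
$$
Let $\alpha$ and $\beta$ be roots or zero. For $u\in Q_a$, the block of $\mathrm{Ad}(u)$ between $\mathfrak g_\alpha$ and $\mathfrak g_\beta$ has norm $O_R(e^{-|\alpha(a)-\beta(a)|/2})$. So the sets $Q_a$ lie in a single compact set $Q'$. As $\delta(a)\to\infty$, any limit of points of $Q_a$ normalises the two opposite minimal parabolic subalgebras. It therefore lies in $Me^{\fa}$, where $M$ is the centraliser of $\fa$ in $K$. Put $Q''=Q'\cap Me^{\fa}$.

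The action of $e^{\fa}\cong\R^k$ on $Y/M$ is essentially free: stabilisers are almost everywhere constant, and every non-trivial element is mixing. The Rokhlin lemma for $\R^k$-actions \cite{Li} gives a tower over an arbitrarily large cube which covers all but an arbitrarily small part of $Y/M$. Cut the cube in half, remove a margin of fixed width from each half, and lift to $Y$. Passing to compact subsets, we obtain compact sets $Z,Z'\subset Y$, each of measure at least $1/3$, with $ZQ''\cap Z'=\emptyset$. By compactness, when $\delta(a)$ is large,
\begin{equation}\label{disjoint}
ZQ_a\cap Z'=\emptyset.
\end{equation}

Let $E$ be the set of $\gamma\in\Gamma(a)$ such that $\Gamma ge^{a/2}\in Z$ for some $g\in U_{R_0}(\gamma,a)$. Define $E'$ in the same way from $Z'$. By part 2 of Lemma \ref{transfer}, both sets have at least $c\,\#\Gamma(a)$ elements, with $c$ independent of $R$.

Suppose that $\gamma\in E$ and $\gamma'=\sigma\gamma\sigma'\in E'$ with $l(\sigma)+l(\sigma')\le R$. Let $g$ and $g'$ be the corresponding elements of $G$. Then $(\sigma g)^{-1}g'$ and $(\sigma ge^a)^{-1}g'e^a$ both belong to $Q$. Therefore
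$$
u=(\sigma ge^{a/2})^{-1}g'e^{a/2}\in Q_a .
$$
Since $\Gamma ge^{a/2}u=\Gamma g'e^{a/2}$, this contradicts \eqref{disjoint}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
Pass to a subsequence so that Lemma \ref{split} gives $E_j,E'_j\subset\Gamma(a_j)$ with $\dist(E_j,E_j')>j^2$. Since $\dist(\gamma,\gamma')\ge|l(\gamma)-l(\gamma')|$, we may also assume that $\|a_j\|\ge j^4$ and that the $j^2$-neighbourhoods of the shells $\Gamma(a_j)$ are disjoint. Put
$$
f(\gamma)=\sup_j\,\max\Bigl\{0,\ j-\sqrt{\dist(\gamma,E_j)}\Bigr\},\qquad|\gamma|=l(\gamma)+2\sqrt{l(\gamma)}+f(\gamma).
$$
Then $f=j$ on $E_j$ and $f=0$ on $E_j'$, while $l+2\sqrt l$ varies by a bounded amount on each shell. Also $f(\gamma)=o(l(\gamma))$.

It remains to check subadditivity. Let $l_i=l(\gamma_i)$ and suppose that $l_1\le l_2$; the other case is symmetric. Since $\dist(\gamma_1\gamma_2,\gamma_2)\le l_1$, we have
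$$
f(\gamma_1\gamma_2)\le f(\gamma_2)+\sqrt{l_1},\qquad2\sqrt{l(\gamma_1\gamma_2)}\le2\sqrt{l_1+l_2}\le2\sqrt{l_2}+\sqrt{l_1}.
$$
Adding these to $l(\gamma_1\gamma_2)\le l_1+l_2$ gives $|\gamma_1\gamma_2|\le|\gamma_1|+|\gamma_2|$.
\end{proof}

\section{The Euclidean algorithm}

We now prove Theorem \ref{euclid}. Let $v$ be uniformly distributed on $\{1,\dots,X\}^n$, write $\mathbb E$ for expectation, and let $\chi$ be the indicator function of the primitive vectors. Note that $\mathbb E\chi\ge1-\sum_pp^{-3}>1/2$.

For $q\ge1$ let $V_q$ be the set of vectors in $(\Z/q\Z)^{n-1}$ whose entries generate $\Z/q\Z$. The group $\SL_{n-1}(\Z)$ acts transitively on $V_q$. Its elementary generators are $\epsilon$-expanding on $V_q$, with $\epsilon>0$ independent of $q$. This follows from Selberg's $3/16$ theorem when $n=3$, and from Kazhdan's property (T) when $n\ge4$; see \cite{Lu}.

\begin{lemma}\label{slices}
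There are numbers $M_1(q)$ and $M_2(q)$, $q\ge1$, and constants $C,c_1>0$, such that
$$
\mathbb E\bigl[\chi\,e^{c_1|s(v)-M_i(v_i)|}\bigr]\le C\qquad(i=1,2).
$$
\end{lemma}

\begin{proof}
We treat $i=1$; the case $i=2$ is the same. For $z\in V_q$ let $\tilde z\in\{1,\dots,q\}^{n-1}$ be its lift, and put $s_q(z)=s(q,\tilde z)$. An elementary generator changes $s_q$ by at most $2$: one operation applies the generator, and at most one more adds or subtracts the first coordinate $q$. By Lemma \ref{conc}, $s_q$ has exponential tails about its median $M_1(q)$, uniformly in $q$.

Now condition on $v_1=q$, and let $z$ be the reduction of $(v_2,\dots,v_n)$ modulo $q$. Each value of $z$ has probability at most $(2/q)^{n-1}$, and $v$ is primitive exactly when $z\in V_q$. The vector $v$ is obtained from $(q,\tilde z)$ by a matrix in $\SL_n(\Z)$ with entries at most $X/q$ in absolute value. So \eqref{lmr} gives
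$$
|s(v)-s_q(z)|\le C_2\bigl(1+\log(X/q)\bigr).
$$
For small $c_1$, the conditional expectation is therefore at most $C(X/q)^{1/2}$. The average of this over $q\le X$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{euclid}]
By Lemma \ref{slices}, $s(v)$ is close both to a function of $v_1$ and to a function of $v_2$. We use the independence of $v_1$ and $v_2$ to show that it is close to a constant. Put
$$
W=\exp\Bigl(\frac{c_1}6\,|M_1(v_1)-M_2(v_2)|\Bigr),\qquad g=\gcd(v_1,v_2).
$$
Lemma \ref{slices} and the Cauchy--Schwarz inequality give $\mathbb E[\chi W^3]\le C$.

Given $v_1$ and $v_2$, the vector $v$ is primitive whenever $v_3\equiv1\pmod g$, and this has probability at least $1/g$. Hence $\mathbb E[W^3/g]\le C$. Also $\mathbb E[g^{1/2}]\le\sum_{j\ge1}j^{-3/2}$, because $g=j$ has probability at most $j^{-2}$. By H\"older's inequality,
$$
\mathbb E[W]\le\mathbb E[W^3/g]^{1/3}\,\mathbb E[g^{1/2}]^{2/3}\le C .
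$$

So there is a value $q$ of $v_2$ for which $s_X=M_2(q)$ satisfies
$$
\mathbb E\bigl[e^{c_1|M_1(v_1)-s_X|/6}\bigr]\le C.
$$
Using Lemma \ref{slices} and the Cauchy--Schwarz inequality once more,
$$
\mathbb E\bigl[\chi\,e^{c_1|s(v)-s_X|/12}\bigr]\le C .
$$
Markov's inequality now gives the tail bound.

Finally, an operation at most doubles the largest entry, so $s(v)\ge\log_2\max_iv_i$. On the other hand, a primitive $v$ is the first column of a matrix in $\SL_n(\Z)$ of norm $X^{O(1)}$, so $s(v)\le C\log X$ by \eqref{lmr}. Hence $s_X\asymp\log X$.
\end{proof}

\end{document}
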